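\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thrm}{Theorem}
\renewcommand{\thethrm}{\Alph{thrm}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\bi}{\mathbf i}
\newcommand{\bu}{\mathbf u}
\newcommand{\V}{\mathbf V}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\BB}{\mathbf B}
\newcommand{\KK}{\mathbf K}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ket}[1]{|#1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}

\title[Affine flag varieties and BMW algebras]{Affine flag varieties and Birman--Murakami--Wenzl algebras at roots of unity}
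\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Ariki, the canonical basis of quantum affine $\mathfrak{sl}_e$ governs the affine and cyclotomic Hecke algebras at roots of unity. We prove an analogue for the Birman--Murakami--Wenzl (BMW) algebras over $\C$. The role of quantum affine $\mathfrak{sl}_e$ is taken by its coideal subalgebras arising from affine flag varieties of classical type. For integral parameters of symplectic or even orthogonal type, which include all integral parameters when $e$ is odd, we express the characters of the simple modules of the affine BMW algebras in terms of Kazhdan--Lusztig polynomials of affine types $B$, $C$, $D$. We obtain the decomposition numbers of the cyclotomic BMW algebras of every level, and show that these algebras are graded. The proof realizes the affine Kauffman category as a stable limit of categories of singular Soergel bimodules.
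\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

\subsubsection{}
Ginzburg--Vasserot \cite{GV} and Lusztig \cite{Lu99} constructed quantum affine $\mathfrak{sl}_e$ and its canonical basis from affine flag varieties of type $A$. This basis has a well-known meaning in representation theory. Settling a conjecture of Lascoux, Leclerc and Thibon \cite{LLT}, Ariki \cite{Ar} showed that it describes the simple modules of the affine Hecke algebras of type $A$ at a root of unity, and the decomposition numbers of all their cyclotomic quotients.

Fan, Lai, Li, Luo and Wang \cite{FLLLW} carried the geometric construction over to affine type $C$. They obtained four families of coideal subalgebras of quantum affine $\mathfrak{sl}_e$, each with a canonical basis, and they predicted that such quantum symmetric pairs would control modular representation theory in classical types. In Schur--Weyl duality for the classical groups, Hecke algebras are replaced by BMW algebras. So the prediction calls for an analogue of Ariki's theorem for the affine and cyclotomic BMW algebras.

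\subsubsection{}
The cyclotomic BMW algebras are cellular \cite{RX,WY}, and their simple modules are classified \cite{RS12}. At level one, their decomposition numbers were obtained by Rui and Si from tilting modules of quantum groups \cite{RS15}. For the degenerate (Nazarov--Wenzl) algebras over $\C$, where only finite Weyl groups appear, one can use parabolic category $\mathcal O$ \cite{ES,RSo}. Recently Brundan--Savage--Webster \cite{BSW} and Gao--Rui--Song \cite{GRS26} constructed actions of the $2$-categories of \cite{BWW} from the degenerate affine Brauer category. To our knowledge, neither the characters of the simple modules of affine BMW algebras at roots of unity, nor the decomposition numbers in higher level, have been determined.

\subsection{The goal}

\subsubsection{}
Fix $e\ge2$ and a primitive $2e$-th root of unity $\zeta\in\C$, and put $I=\zeta^{\ZZ}$. Let $\BB_n(\omega)$ be the affine BMW algebra over $\C$ with parameters $\zeta,\rho$ and loop values $\omega_1,\omega_2,\dots$; see Section~\ref{sec:cat}. With $\delta=\zeta-\zeta^{-1}$, we record the parameters in the series
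\begin{equation}\label{eq:O}
\cO(u)=\rho-\frac{\delta}{u^2-1}+\delta\sum_{k\ge1}\omega_ku^{-k}.
\end{equation}
We assume throughout:
\begin{enumerate}
\item[(H1)] $\cO$ is a rational function with all zeros and poles in $I$, and
\[\cO(u)\cO(u^{-1})=1-\delta^2(u-u^{-1})^{-2};\]
\item[(H2)] $\rho\in-\zeta^{2\ZZ+1}$.
\end{enumerate}
Condition (H1) holds for every admissible cyclotomic quotient whose parameters lie in $I$, and it implies $\rho\in I$. Changing the sign of the crossing replaces $(\zeta,\rho)$ by $(\zeta^{-1},-\rho)$, so our results cover all $\rho\in\pm\zeta^{2\ZZ+1}$. For odd $e$ this is no restriction. The same change of sign identifies $(\zeta,\rho)$ with $(-\zeta,-\rho)$, which covers roots of unity of odd order.

We do not treat the case of even $e$ with $\rho\in\zeta^{2\ZZ}$, eigenvalues outside $I$, or fields of positive characteristic.

\subsubsection{}
The set $I$, with edges joining $i$ to $\zeta^2i$, consists of two Dynkin diagrams of type $A^{(1)}_{e-1}$. The map $i\mapsto i^{-1}$ is an involution of each. The four involutions that occur are those of \cite{FLLLW}, and each comes with an affine Weyl group:
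\begin{center}
\begin{tabular}{|c|c|c|}
\hline
 & odd powers of $\zeta$ & even powers of $\zeta$\\ \hline
$e$ even & $\jmath\jmath$, affine type $C$ & $\imath\imath$, affine type $D$\\ \hline
$e$ odd & $\jmath\imath$, affine type $B$ & $\imath\jmath$, affine type $B$\\ \hline
\end{tabular}
\end{center}

\subsection{An overview}

\subsubsection{}
To $\cO$ and a large integer $M$ we attach a lattice $\cP$ and a point $a\in\cP$. The tensor space $\ZZ[\cP]$ carries Chevalley operators $f_i$ $(i\in I)$ and a canonical basis $\{K_c\}_{c\in\cP}$, given by Kazhdan--Lusztig polynomials at $1$; see \S\ref{sec:K}. For $\bi=(i_1,\dots,i_k)$ put $f_\bi=f_{i_k}\cdots f_{i_1}$, and write
\begin{equation}\label{eq:m}
f_\bi\ket a=\sum_c m_{\bi,c}\,K_c .
\end{equation}
Let $e(\bi)$ denote the projection of a module onto the generalized $\bi$-eigenspace of the Jucys--Murphy elements. We call a module \emph{integral} if it is finite-dimensional and all these eigenvalues lie in $I$.

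\begin{thrm}[Theorem~\ref{thm:char}]
Let $M$ be large in terms of $n$. The simple integral $\BB_n(\omega)$-modules $D_c(n)$ are indexed by the points $c$ such that $m_{\bi,c}\ne0$ for some $\bi\in I^n$, and
\[\dim e(\bi)D_c(n)=m_{\bi,c}\qquad(\bi\in I^n).\]
\end{thrm}

Now let $\BB_n^\bu$ be an admissible cyclotomic quotient of level $r$, with cell modules $S_n(\lambda)$ indexed by $r$-multipartitions. On the Fock space spanned by the $r$-multipartitions, let $f_i$ act by adding a box of residue $i$ or removing a box of residue $i^{-1}$.

\begin{thrm}[Theorem~\ref{thm:dec}]
For $c$ as in Theorem A, there is a rational linear combination $G_c$ of the words $f_\bi$ of length at most $n$ such that $G_c\ket a=K_c$. For any such $G_c$,
\[[S_n(\lambda):D_c(n)]=\text{the coefficient of $\ket\lambda$ in }G_c\ket\emptyset .\]
\end{thrm}

\begin{thrm}[Theorem~\ref{thm:graded}]
The algebra $\BB^\bu_n$ is a quotient, by a homogeneous ideal, of an algebra of morphisms between singular Soergel bimodules. In particular it is $\ZZ$-graded.
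\end{thrm}

\subsubsection{}
We first let the affine Kauffman category act by explicit operators on tensor powers of a bimodule over the character ring of $\mathrm{Sp}_{2N}$. Completed at a root of unity, these tensor powers become singular Soergel bimodules. The main step is a stabilization result, Proposition~\ref{prop:stable}: as $N\to\infty$, this action becomes an equivalence in any given range of degrees.

Several ideas are borrowed. The bimodules are modelled on the quantum Satake equivalences of Elias \cite{El} and Cautis--Kamnitzer \cite{CK} in type $A$. Comparing a diagrammatic category with flag varieties of growing size goes back to Khovanov--Lauda \cite{KL}, and to \cite{BSWW} for isotropic flags. Our triangularity argument is in the spirit of Libedinsky's light leaves \cite{Li}. The series \eqref{eq:O} comes from \cite{BB}, and gradings were first obtained by completion in \cite{BK,Ro}.

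\subsection{The organization}
In Section~\ref{sec:cat} we recall the affine Kauffman category and define the basis $K_c$. In Section~\ref{sec:bim} we construct the action on bimodules, and in Section~\ref{sec:stab} we prove that it stabilizes. Theorem A is proved in Section~\ref{sec:soe}, and Theorems B and C in Section~\ref{sec:cyc}.

\section{The affine Kauffman category and the canonical basis}\label{sec:cat}

This section sets up the two sides of Theorem A.

\subsection{The affine Kauffman category}
Let $\Bbbk$ be a commutative ring with units $q$, $\rho$ and $\delta=q-q^{-1}$. The affine Kauffman category is the strict $\Bbbk$-linear monoidal category with objects $0,1,2,\dots$, generated by $\cup:0\to2$, $\cap:2\to0$ and invertible morphisms $T:2\to2$, $X:1\to1$. Put $E=\cup\cap$. A subscript $s$ means that a generator is placed to the right of $s-1$ vertical strands. The relations are
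\begin{gather}
\cap_1\cup_2=1=\cap_2\cup_1,\qquad \cap\cup=1+(\rho-\rho^{-1})/\delta,\label{K1}\\
T-T^{-1}=\delta(1-E),\qquad \cap T=\rho^{-1}\cap,\qquad T\cup=\rho^{-1}\cup,\label{K2}\\
\cap_1T_2^{\pm1}=\cap_2T_1^{\mp1},\qquad T_1T_2T_1=T_2T_1T_2,\label{K3}\\
TX_1T=X_2,\qquad \cap X_1X_2=\cap.\label{K4}
\end{gather}
The loops $\omega_k=\cap X_1^k\cup$ $(k\ge1)$ generate $\End(0)$, which acts on all morphism spaces from the far left. Once the loops are specialized to scalars, $\End(n)$ is the affine BMW algebra \cite{GH,GRS22}.

A \emph{matching} is a fixed-point-free involution $\pi$ of $\{1,\dots,2m\}$. A position $s$ is \emph{opening} if $s<\pi(s)$, and \emph{closing} otherwise. A \emph{crossing} is a pair $(s,s')$ with $s<s'<\pi(s)<\pi(s')$. Let $t$ be the first closing position, let $s=\pi(t)$, and let $\pi'$ be obtained by deleting $s$ and $t$. Define $D_\pi:0\to2m$ recursively by $D_\emptyset=1$ and
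\begin{equation}\label{eq:D}
D_\pi=T_sT_{s+1}\cdots T_{t-2}\cup_{t-1}D_{\pi'} .
\end{equation}
This is a tangle without superfluous crossings that realizes $\pi$. We use the spanning half of the basis theorem of \cite{GH,GRS22}:
\begin{equation}\label{eq:span}
\Hom(0,2m)=\sum_\pi\End(0)[X_s^{\pm1}: s\text{ opening for }\pi]\,D_\pi .
\end{equation}

Take $\Bbbk=\C$ and $q=\zeta$, specialize the loops as in \eqref{eq:O}, and set
\[\KK(\omega)=\bigoplus_{k,k'\le n}\Hom(k,k').\]
A $\KK(\omega)$-module $D$ has components $D(k)$ for $0\le k\le n$, and $D\mapsto D(n)$ is a bijection from the simple modules with $D(n)\ne0$ to the simple $\BB_n(\omega)$-modules. For $k\ge1$ the morphism $\cup_{k+1}:k\to k+2$ has a left inverse and commutes with $X_1,\dots,X_k$. So such a $D$ is integral if and only if $D(n)$ is.

\subsection{The canonical basis}\label{sec:K}
Put $J=\{\pm1,\dots,\pm N\}$. For $b\in\ZZ^N$ write $b_{-j}=-b_j$, and let $\epsilon_j$ be the unit vectors, with $\epsilon_{-j}=-\epsilon_j$. Set
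\[g_x(u)=\frac{1-xu}{u-x},\qquad \cO_0(u)=-\frac{\zeta u-\zeta^{-1}u^{-1}}{u-u^{-1}}.\]

\begin{lem}\label{lem:a}
For each large even $M$ there are $N$ and $a\in\ZZ^N$ such that $\cO=\cO_0\prod_{j\in J}g_{\zeta^{a_j+1}}$, and each element of $I$ occurs $M+O(1)$ times among the $\zeta^{a_j}$, $j\in J$.
\end{lem}

\begin{proof}
By (H1), $F=\cO/\cO_0$ satisfies $F(u)F(u^{-1})=1$. So $F$ is, up to sign, a product of factors $g_x$ with $x\in I$. As $g_1=-1$ and $g_{-1}=1$, we can write $F=\prod g_x$ with an even number of factors. Evaluation at $\infty$ gives $\rho=-\zeta\prod x$. By (H2) the factors can be arranged in pairs $x,x'$ with $xx'=\zeta^{2k}$, $k\ge1$.

Since $g_xg_{x^{-1}}=1$, a string of coordinates $b,b+2,\dots,b+2k-2$ contributes $g_{\zeta^{b+2k-1}}g_{\zeta^{1-b}}$. For suitable $b$ this is $g_xg_{x'}$. A string with $k=e$ contributes $1$, and we add $M/2$ such strings of each parity.
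\end{proof}

Fix such an $a$ and put $\cP=a+2\ZZ^N$. Let $W_0$ be the group of signed permutations, and let $W=2e\ZZ^N\rtimes W_0$ act on $\mathbb R^N$. Let $W'$ be generated by the reflections in $W$ that fix some point of $\cP$. It preserves $\cP$. It is a product of two affine Weyl groups, one for the even and one for the odd coordinates, of the types listed in the introduction. The stabilizer $W_b\subset W$ of a point $b\in\cP$ is generated by reflections, so it lies in $W'$.

Fix an alcove $\mathsf A$ of $W'$ whose closure contains $a$. This makes $W'$ a Coxeter group. For $c\in\cP$, let $\bar c$ be its conjugate in $\overline{\mathsf A}$, and let $w_c\in W'$ be the longest element with $w_c\bar c=c$. On the free abelian group $\ZZ[\cP]$ define
\[
f_i\ket c=\sum_{j\in J,\ \zeta^{c_j+1}=i}\ket{c+2\epsilon_j},\qquad
K_c=\sum_{c'\in W'c}P_{w_{c'},w_c}(1)\,\ket{c'},
\]
where $P_{x,w}$ is the Kazhdan--Lusztig polynomial of $W'$. The $K_c$ form a basis, and \eqref{eq:m} defines the integers $m_{\bi,c}$.

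\begin{rem}
For even $e$, the even coordinates of $\cP$ index the standard basis of the tensor space of affine type $C$ in \cite{FLLLW}. The $f_i$ with $i$ an odd power of $\zeta$ are the Chevalley generators of the coideal algebra $\mathbf U^{\mathfrak c}_e$ at $v=1$. The corresponding $K_c$ in \eqref{eq:m} come from the canonical basis of the Lusztig algebra, and increasing $M$ is the stabilization procedure of that paper. The other three entries of the table correspond to the Schur duality of \cite{FLLLWW} with one or both end parameters equal to $1$. These identifications are not used in the proofs.
\end{rem}

\section{A realization on bimodules}\label{sec:bim}

In this section $q$ is an indeterminate, $\Bbbk=\C[q^{\pm1},\delta^{-1}]$ and $\rho=-q^{2N+1}$. We construct a monoidal functor from the affine Kauffman category to bimodules.

\subsection{Paths}
Let $R=\Bbbk[z_1^{\pm1},\dots,z_N^{\pm1}]$, with $z_{-j}=z_j^{-1}$, and let $Z=R^{W_0}$. For $\mu\in\ZZ^N$ let $\sigma_\mu$ be the automorphism $z_j\mapsto q^{2\mu_j}z_j$ of $R$. Put
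\[\varphi(u)=\prod_{j=1}^N(q^{-1}u+qu^{-1}-z_j-z_j^{-1})=(qu)^{-N}\prod_{j\in J}(u-qz_j).\]
Let $\V$ be the ring of $W_0$-equivariant functions $J\to R$, and let $X\in\V$ be the function $j\mapsto qz_j$. Then $\V=Z[X^{\pm1}]/(\varphi(X))$. We make $\V$ a $Z$-bimodule: $F\in Z$ acts on the left by $F$, and on the right by the function $j\mapsto\sigma_{\epsilon_j}F$.

A \emph{path} of length $k$ is a sequence $p\in J^k$. Put $\mu_s(p)=\epsilon_{p_1}+\dots+\epsilon_{p_s}$. We call $\mu_k(p)$ the \emph{endpoint}, and call $p$ \emph{closed} if its endpoint is $0$. We identify $\V^{\otimes k}$ with a ring of $R$-valued functions on paths, by
\[(g_1\otimes\dots\otimes g_k)(p)=\prod_s\sigma_{\mu_{s-1}(p)}\bigl(g_s(p_s)\bigr).\]
It is free over $Z$ of rank $(2N)^k$. It is generated as a $Z$-algebra by $X_1,\dots,X_k$, where $X_s$ takes the value $x_s(p)=\sigma_{\mu_{s-1}(p)}(qz_{p_s})$. A left $Z$-linear map between tensor powers has a matrix indexed by pairs of paths. It is a bimodule map exactly when it \emph{preserves endpoints}, that is, when its entries vanish unless the two endpoints agree.

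Let $\kappa(j)$ be the value of $u\varphi'(u)$ at $u=qz_j$. Put $\kappa_s(p)=\sigma_{\mu_{s-1}(p)}\kappa(p_s)$ and $\kappa(p)=\prod_s\kappa_s(p)$. Writing $\doteq$ for equality up to a unit, we have
\begin{equation}\label{eq:kappa}
\kappa_s(p)\doteq\prod_{j\ne p_s}\bigl(x_s(p)-\sigma_{\mu_{s-1}(p)}(qz_j)\bigr).
\end{equation}
For a Laurent polynomial $g$, the sum $\sum_jg(qz_j)/\kappa(j)$ is minus the sum of the residues of $g\,du/(u\varphi)$ at $0$ and $\infty$. The extreme coefficients of $\varphi$ are units, so this sum is a polynomial in the coefficients of $g$ and $\varphi$. It vanishes for $g=1$. Summing over one step at a time, starting with the last, we obtain
\begin{equation}\label{eq:int}
\sum_p g(p)/\kappa(p)\in R\qquad\text{for } g\in R[X_1^{\pm1},\dots,X_k^{\pm1}].
\end{equation}

\subsection{The generators}
Define
\[\cap(g)=\sum_j\frac{g(j,-j)}{\kappa(j)},\qquad \cup(1)(j,l)=\delta_{l,-j}\,\kappa_2(j,-j).\]
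Since $x_2(j,-j)=x_1(j,-j)^{-1}$, the map $\cap$ takes values in $Z$. The function $\cup(1)$ lies in $\V^{\otimes2}$: it is the value at $u=X_2$ of the Laurent polynomial $\sigma_{\epsilon_j}\varphi(u)/(X_1u-1)$.

Write $x_j=qz_j$ and $w(j)=\kappa_2(j,-j)/\kappa(j)$. From the first formula for $\varphi$ we get
\begin{equation}\label{eq:k2}
\kappa_2(j,-j)=-\frac{(qx_j-q^{-1}x_j^{-1})\,\varphi(x_j^{-1})}{\delta\,(x_j-x_j^{-1})}.
\end{equation}
Hence a partial fraction expansion gives
\begin{equation}\label{eq:ON}
-\frac{qu-q^{-1}u^{-1}}{u-u^{-1}}\cdot\frac{\varphi(u^{-1})}{\varphi(u)}=\rho-\frac\delta{u^2-1}+\delta\sum_j\frac{w(j)x_j}{u-x_j}.
\end{equation}
The left side equals $\rho^{-1}$ at $u=0$ and vanishes at $u=x_j^{-1}$. Therefore
\begin{equation}\label{eq:w}
\sum_lw(l)=1+\frac{\rho-\rho^{-1}}\delta,\qquad \frac\delta{1-x_j^2}-\delta\sum_l\frac{w(l)}{1-x_jx_l}=\rho^{-1}.
\end{equation}

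Put $B(x,y)=(q^{-1}y-qx)/(y-x)$. For $l\ne-j$, with $x=x_1(j,l)$ and $y=x_2(j,l)$, define
\begin{align}
(Tg)(j,l)&=\frac{\delta y}{y-x}\,g(j,l)+B(x,y)\,g(l,j),\label{eq:T1}\\
(Tg)(j,-j)&=\frac{\delta\,g(j,-j)}{1-x_j^2}-\delta\,\kappa_2(j,-j)\sum_{l}\frac{g(l,-l)}{\kappa(l)(1-x_jx_l)}.\label{eq:T2}
\end{align}
If $l=j$, then $y=q^2x$ and $B(x,y)=0$. All the operators just defined preserve endpoints.

\begin{prop}\label{prop:Phi}
These formulas define a monoidal functor $\Phi$ from the affine Kauffman category to $Z$-bimodules, with $\Phi(1)=\V$ and $\Phi(\omega_k)=\sum_jw(j)x_j^k$.
\end{prop}

\begin{proof}
(1) The relations \eqref{K1} and $\cap X_1X_2=\cap$ follow from the definitions and \eqref{eq:w}. The second identity in \eqref{eq:w} gives $\cap T=\rho^{-1}\cap$ and $T\cup=\rho^{-1}\cup$. Put $T'=T-\delta(1-E)$. Comparing matrix entries gives
\begin{equation}\label{eq:dot}
TX_1=X_2T',\qquad X_1T=T'X_2 .
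\end{equation}

(2) We claim $T(1)=q$. This is clear in \eqref{eq:T1}. In \eqref{eq:T2}, the residue theorem gives $\sum_l\kappa(l)^{-1}(1-x_jx_l)^{-1}=\varphi(x_j^{-1})^{-1}$. By \eqref{eq:k2} the value is
\[\frac\delta{1-x_j^2}+\frac{qx_j-q^{-1}x_j^{-1}}{x_j-x_j^{-1}}=q.\]
Since $X_1,X_2$ generate $\V^{\otimes2}$, it follows from \eqref{eq:dot} that $T$ preserves $\V^{\otimes2}$.

By (1), $T$ commutes with $T'$. So \eqref{eq:dot} shows that $TT'$ commutes with $X_1$ and $X_2$. As $E(1)=0$, we have $TT'(1)=1$. Hence $T'=T^{-1}$, and \eqref{K2} and \eqref{K4} hold.

(3) Let $\Pi=\cap_1T_2-\cap_2T_1^{-1}:\V^{\otimes3}\to\V$. Using $\cap_1E_2=\cap_2$ and $\cap_2E_1=\cap_1$, we find
\begin{align*}
\cap_1T_2X_2&=X(\cap_1T_2-\delta\cap_1+\delta\cap_2),\\
\cap_2T_1^{-1}X_2&=X(\cap_2T_1^{-1}-\delta\cap_1+\delta\cap_2).
\end{align*}
Thus $\Pi X_2=X\Pi$. So the only entries of $\Pi$ that can be nonzero are in row $l$ and column $(j,l,-j)$ with $j\ne\pm l$. Such an entry equals
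\[\frac{B(x_j^{-1},x_l)}{\kappa(j)}-\frac{B(x_l,x_j)}{\sigma_{\epsilon_l}\kappa(j)}.\]
It vanishes, because
\[\frac{\sigma_{\epsilon_l}\kappa(j)}{\kappa(j)}=\frac{(q^{-1}x_j-qx_l)(x_jx_l-1)}{(x_j-x_l)(q^{-1}x_jx_l-q)}=\frac{B(x_l,x_j)}{B(x_j^{-1},x_l)}.\]
The relation with the opposite signs follows from \eqref{K2}, and the analogous relations for $\cup$ follow from \eqref{K1}.

(4) Let $\Delta=T_1T_2T_1-T_2T_1T_2$. By (3), $E_1T_2T_1=E_1E_2=T_2T_1E_2$. Hence $\Delta E_2=0$. Since $T^2=1+\delta T-\delta\rho^{-1}E$, we also get
\[T_1\Delta+\Delta T_2=T_1^2T_2T_1-T_2T_1T_2^2=\delta\Delta.\]
So $T_1\Delta=-\Delta T_2^{-1}$, and symmetrically $T_2\Delta=-\Delta T_1^{-1}$. Now \eqref{K4} gives
\[\Delta X_1=X_3T_2^{-1}T_1^{-1}\Delta T_2^{-1}T_1^{-1}=X_3\Delta.\]
Writing $X_2=T_1X_1T_1$ and $X_3=T_2X_2T_2$, we deduce $\Delta X_2=X_2\Delta$ and $\Delta X_3=X_1\Delta$. Finally $\Delta(1)=0$ by (2), so $\Delta=0$.
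\end{proof}

Let $\KK_Z=Z\otimes_{\End(0)}\bigoplus_{k,k'\le n}\Hom(k,k')$. Let $\fm\subset Z$ be the maximal ideal of the point $q=\zeta$, $z_j=\zeta^{a_j}$. Note that $\varphi(u^{-1})/\varphi(u)=\prod_jg_{x_j}(u)$. Comparing \eqref{eq:ON} with \eqref{eq:O} and Lemma~\ref{lem:a}, we see that
\[\KK_Z/\fm\KK_Z=\KK(\omega).\]

\section{Stabilization}\label{sec:stab}

In this section we show that $\Phi$, completed at $\fm$, is bijective in a range of degrees that grows with $M$. The symbols $O(1)$ and $C$ denote quantities bounded independently of $M$.

\subsection{Completion and grading}\label{sec:compl}
Let $S=\C[y_1,\dots,y_N,\hbar]$, with generators of degree one, and let $\hat S$ be its completion. Put $q=\zeta\exp\hbar$. An element $g=(2e\mu,w)\in W$ acts on $(y,\hbar)$ by $y\mapsto wy-2e\hbar\mu$, fixing $\hbar$. For $F\in Z$ and $b\in\cP$, let $F_b\in\hat S$ be obtained by substituting $z_j=q^{b_j}\exp y_j$. Then
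\begin{equation}\label{eq:chart}
F_{gb}(gy)=F_b(y),
\end{equation}
and $F\mapsto F_b$ identifies the completion of $Z$ at $(\zeta,\zeta^b)$ with $\hat S^{W_b}$. We embed $R$ in $\hat S$ by the substitution for $b=a$, and put $\hat Z=\hat S^{W_a}$. Let $\ord$ denote the order of vanishing at the origin, extended to fractions.

We have $x_s(p)=i_s(p)\exp\xi_s(p)$, where $i_s(p)\in I$ and $\xi_s(p)$ is a linear form. The ring $\hat\V^k=\hat Z\otimes_Z\V^{\otimes k}$ is generated over $\hat Z$ by the idempotents $e(\bi)$ and the functions $\xi_s$. So it is the completion of a graded ring of functions on paths. By \eqref{eq:kappa} and Lemma~\ref{lem:a},
\begin{equation}\label{eq:ord}
\ord\kappa_s(p)=M+O(1).
\end{equation}

Let $\cA(k,k')$ be the space of $\hat Z$-linear maps $\hat\V^k\to\hat\V^{k'}$ that preserve endpoints, and let $\cA=\bigoplus_{k,k'\le n}\cA(k,k')$. This is the completion of a graded algebra. If the matrix entries of a map in $\cA(k,k')$ are homogeneous of degree $d$, we give it the \emph{normalized degree} $d-(k'-k)M/2$. Let $\cA_{\ge d}$ be the part of normalized degree at least $d$. By \eqref{eq:ord}, the operators $\cup_s$, $\cap_s$, $T_s^{\pm1}$, $X_s^{\pm1}$ have normalized degrees bounded below independently of $M$.

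\subsection{Types of closed paths}
The space $\cA(0,2m)$ consists of the $f\in\hat\V^{2m}$ supported on closed paths. Here we take $m\le n$, and we write $D_\pi$ for $\Phi(D_\pi)$.

A step of a closed path changes one coordinate. Call the step opening if it moves that coordinate away from $0$, and closing otherwise. Match each closing step with the latest unmatched opening step in the same coordinate. The resulting matching is the \emph{type} of the path. Matched steps $s,t$ satisfy $x_sx_t=1$. A closed path is \emph{generic} if different matched pairs use different coordinates.

Read a matching from left to right. At each position one chooses either to open, or to close one of the positions that are still open. We order these choices by
\[\text{open}\ <\ \text{close }s\ <\ \text{close }s'\qquad(s<s'),\]
and we order matchings lexicographically by their choices.

\begin{lem}\label{lem:D}
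Let $p$ be generic. If its type is less than $\pi$, then $D_\pi(p)=0$. If its type is $\pi$, then
\[D_\pi(p)\doteq\prod_{t\text{ closing}}\kappa_t(p)\prod_{(s,s')\text{ crossing}}\frac{x_{s'}-q^2x_s}{x_{s'}-x_s}.\]
\end{lem}

\begin{proof}
Use the notation of \eqref{eq:D}. In both cases the first $t-1$ steps of $p$ are opening, so they lie in distinct coordinates. Hence $T_s\cdots T_{t-2}$ acts at $p$ by \eqref{eq:T1}. Each term of the expansion has one of the steps $s,\dots,t-1$ of $p$ in position $t-1$, and it vanishes unless step $t$ closes that step. So $D_\pi(p)=0$ if step $t$ is opening or closes a position before $s$.

If step $t$ closes $s$, only the term using all the transpositions survives. Then
\[D_\pi(p)=\kappa_t(p)\,D_{\pi'}(p')\prod_{s<s'<t}B(x_s,x_{s'}),\]
where $p'$ is $p$ with steps $s$ and $t$ deleted. The pairs $(s,s')$ here are exactly the crossings involving $s$. The closing steps of $p'$ have the same factors $\kappa$ as in $p$. The lemma follows by induction.
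\end{proof}

\begin{lem}\label{lem:div}
There is a constant $C$ with the following property. Let $f\in\cA(0,2m)$ be homogeneous of normalized degree less than $M-C$.
\begin{enumerate}
\item If $f$ vanishes on all generic paths of types at most $\pi$, then it vanishes on all paths of these types.
\item If $f$ vanishes on all generic paths of types less than $\pi$, then $f(p)\in D_\pi(p)\hat S$ for every generic $p$ of type $\pi$.
\end{enumerate}
\end{lem}

\begin{proof}
By induction on $\pi$, we may assume in both parts that $f$ vanishes on all paths of types less than $\pi$. Put
\[g_\pi=\prod(X_sX_t-1),\]
where the product is over all $s<t$ such that, in $\pi$, the position $s$ is still open on reaching $t$, and ``close $s$'' is greater than the choice made at $t$. Then $g_\pi$ vanishes on every path of type greater than $\pi$.

It does not vanish on any path of type $\pi$. Indeed, $x_sx_t=1$ means that steps $s$ and $t$ traverse the same edge of the same coordinate axis in opposite directions. If $s$ is still open, this forces $t$ to be matched with $s$.

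Let $p$ have type $\pi$. Two paths of type $\pi$ first differ at an opening step. For each opening $s$ choose $J_s\subset J\setminus\{p_s\}$ that contains $p'_s$ whenever $p'$ has type $\pi$, satisfies $f(p')\ne0$, and first differs from $p$ at $s$. Put
\[h=\prod_{s\text{ opening}}\ \prod_{j\in J_s}\bigl(X_s-\sigma_{\mu_{s-1}(p)}(qz_j)\bigr).\]
Then $fg_\pi h$ vanishes away from $p$. So \eqref{eq:int}, with coefficients extended to $\hat S$, gives
\begin{equation}\label{eq:div}
f(p)\,g_\pi(p)\,h(p)\in\kappa(p)\hat S .
\end{equation}

(1) Suppose that $f$ is nonzero on some path of type $\pi$. Choose such a path $p$ step by step, using at each opening step a coordinate not used before whenever this is possible within the support of $f$. Since $p$ is not generic, there is an opening step $s$ at which it is not possible. For this $s$ we can take $|J_s|\le4m$. Thus $\ord h(p)\le(m-1)M+O(1)$. We also have $\ord g_\pi(p)=O(1)$ and $\ord\kappa(p)=2mM+O(1)$. By \eqref{eq:div}, $\ord f(p)\ge(m+1)M-O(1)$. For suitable $C$ this contradicts the bound on the degree.

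(2) Let $p$ be generic and let $s'$ be opening. In a path of type $\pi$ that agrees with $p$ before $s'$, the step $s'$ cannot be $-p_s$ for an open $s$, as that step would be closing. Nor can it be $p_s$ when $(s,s')$ is a crossing, as $s'$ would then close before $s$. Let $J_{s'}$ consist of all the other directions $j\ne p_{s'}$.

The excluded directions contribute $x_{s'}-x_s^{-1}$ and $x_{s'}-q^2x_s$, respectively, to \eqref{eq:kappa}. The factors of the first kind agree, up to units, with the factors of $g_\pi(p)$ at opening positions. The factors of $g_\pi(p)$ at closing positions are $x_{s'}x_{\pi(s)}-1\doteq x_{s'}-x_s$, one for each crossing $(s,s')$. By Lemma~\ref{lem:D}, $\kappa(p)\doteq D_\pi(p)g_\pi(p)h(p)$. Now apply \eqref{eq:div}.
\end{proof}

\subsection{The comparison}

\begin{prop}\label{prop:stable}
There are constants $C$ and $d_\nu$ $(\nu\ge1)$, independent of $M$, such that the following hold for large $M$.
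\begin{enumerate}
\item $\cA=\Phi(\KK_Z)+\cA_{\ge M-C}$.
\item $\cA=\cA_{\ge-C}$.
\item Let $M$ be large in terms of $\nu$, let $x\in\KK_Z$ be a morphism $k\to k'$, and suppose $\Phi(x)\in\cA_{\ge d_\nu}$. Then the image of $x$ in $\KK(\omega)$ is a sum of morphisms, each having a factor $(X_s^{2e}-1)^\nu$ on its source or its target.
\end{enumerate}
\end{prop}

\begin{proof}
Bending the source strands with nested cups identifies morphisms $k\to k'$ with morphisms $0\to k+k'$, on both sides of $\Phi$. This map and its inverse lower normalized degrees by at most $O(1)$. Under the inverse, a dot $X_s$ becomes a dot on the target or an inverse dot on the source. So it suffices to treat morphisms $0\to2m$.

(1) Let $f\in\cA(0,2m)$, and let $f^{\rm low}$ be the sum of its components of normalized degree less than $M-C$, with $C$ as in Lemma~\ref{lem:div}. Suppose that $f^{\rm low}$ vanishes on the generic paths of types less than $\pi$. By Lemma~\ref{lem:div}(2), $f^{\rm low}/D_\pi$ is an $\hat S$-valued function on the generic paths of type $\pi$. It is $W_a$-equivariant.

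These paths form one $W_0$-orbit. The invariants in $R$ of the stabilizer of such a path $p$ are generated over $Z$ by the $x_s(p)^{\pm1}$ with $s$ opening. By flat base change to $\hat Z$, our function is the restriction of some $h_\pi\in\hat Z[X_s^{\pm1}:s\text{ opening}]$. By Lemma~\ref{lem:D}, $(f-h_\pi D_\pi)^{\rm low}$ vanishes on the generic paths of types at most $\pi$.

Running through the matchings in increasing order and applying Lemma~\ref{lem:div}(1), we obtain $(f-\sum h_\pi D_\pi)^{\rm low}=0$. Finally, approximate the coefficients of each $h_\pi$ by elements of $Z$.

(2) This follows from (1) and \eqref{eq:span}, because $\ord D_\pi(p)\ge mM-O(1)$ for all $p$.

(3) By \eqref{eq:span}, write $x=\sum h_\pi D_\pi$ with $h_\pi\in Z[X_s^{\pm1}:s\text{ opening}]$. For each $\bi\in I^m$, the substitution $X_s=i_s\exp\xi_s$ turns $h_\pi$ into an element of $\hat Z[[\xi]]$. Let $\ord h_\pi$ be the least total degree occurring in these expansions. Clearly $\ord h_\pi(p)\ge\ord h_\pi$ for every path $p$.

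Conversely, let $d\le M-O(1)$ and suppose $\ord h_\pi(p)\ge d$ for all generic $p$ of type $\pi$. Then $\ord h_\pi\ge d$. Indeed, a homogeneous component of degree less than $d$ has degree less than $d$ in each $\xi_s$, and it vanishes at all generic paths with the given $\bi$. Once the earlier variables are fixed, $\xi_s$ takes $M+O(1)$ distinct values on these paths. So the component is zero.

Now suppose $\Phi(x)\in\cA_{\ge d}$. For generic $p$ of type $\pi$, Lemma~\ref{lem:D} gives $\ord D_\pi(p)=mM+O(1)$ and
\[\Phi(x)(p)=h_\pi(p)D_\pi(p)+\sum_{\pi'<\pi}h_{\pi'}(p)D_{\pi'}(p).\]
By induction on $\pi$ we get $\ord h_\pi\ge d-O(1)$. So modulo $\fm$, the polynomial $h_\pi$ vanishes to order $d-O(1)$ at every point of $I^m$. If $d$ is large in terms of $\nu$, it lies in the ideal generated by the $(X_s^{2e}-1)^\nu$.
\end{proof}

\begin{cor}\label{cor:stable}
\begin{enumerate}
\item Let $\BB$ be a quotient of $\KK(\omega)$ in which all $(X_s^{2e}-1)^\nu$ vanish. For $M$ large in terms of $\nu$, there is a surjective homomorphism $\Psi:\cA\to\BB$ that kills $\cA_{\ge d_\nu+C}$, such that $\Psi\Phi$ is the quotient map. The same holds for $\cA(n,n)$ and quotients of $\BB_n(\omega)$.
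\item For large $M$, restriction along $\Phi$ is a bijection from the simple $\cA$-modules to the simple integral $\KK(\omega)$-modules.
\end{enumerate}
\end{cor}

\begin{proof}
(1) Given $f\in\cA$, choose $x$ with $f-\Phi(x)\in\cA_{\ge d_\nu+C}$, and let $\Psi(f)$ be the image of $x$. By Proposition~\ref{prop:stable}, $\Psi$ is well defined and multiplicative.

(2) The ideal generated by $\cA_{\ge2C+1}$ lies in $\cA_{\ge1}$, so it is contained in the radical of $\cA$. So is the ideal generated by $\fm$. Hence $\KK(\omega)$ maps onto $\cA/\mathrm{rad}\,\cA$. The simple $\cA$-modules therefore restrict to pairwise non-isomorphic simple integral modules, on which $(X_s^{2e}-1)^{2C+1}=0$.

By (1), every simple integral module arises in this way for some $M$. As $C$ is independent of $M$, all of them satisfy the same nilpotency bound. Applying (1) with $\nu=2C+1$, we see that any large $M$ serves for all of them.
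\end{proof}

\section{Soergel bimodules and simple characters}\label{sec:soe}

In this section we identify $\cA$ with an algebra of morphisms between singular Soergel bimodules, and prove Theorem A.

\subsection{Soergel bimodules}
The action of $W'$ on $S$ is faithful, and comes from a Kac--Moody realization. We use the following facts about the category of graded Soergel $S$-bimodules. It is closed under tensor products and direct summands, and it contains $S\otimes_{S^{W_b}}S$ for $b\in\cP\cap\overline{\mathsf A}$. Its indecomposable objects, up to shift, are bimodules $B_w$ $(w\in W')$, and
\begin{equation}\label{eq:soe}
\text{the generic rank of $B_w$ along the graph of $x$ is }P_{x,w}(1).
\end{equation}
This is the theorem of Soergel \cite{So} and Elias--Williamson \cite{EW}. For realizations such as ours, which are not reflection faithful, combine \cite{Ab} with \cite[Part III]{RW}.

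\begin{prop}\label{prop:soe}
The algebra $\cA$ is the completion of an algebra of morphisms between singular Soergel bimodules. Its simple modules $D_c$ are indexed by the points $c$ with $m_{\bi,c}\ne0$ for some $\bi$ of length at most $n$, and $\dim e(\bi)D_c=m_{\bi,c}$.
\end{prop}

\begin{proof}
A wall of $W'$ is the zero set of an affine function that takes even values on $\cP$ and changes by $0$ or $\pm2$ along a step $b\to b+2\epsilon_j$. So no wall strictly separates the two ends of a step, and they lie in a common closed alcove. The group $W_b$ is transitive on the alcoves around $b$. It is also transitive on the directions $j$ with a given value of $\zeta^{b_j+1}$.

Hence for each word $\bi$ of length $k$ there are points $a=a^0,a^1,\dots,a^k$ of $\cP\cap\overline{\mathsf A}$ such that $a^s=a^{s-1}+2\epsilon_j$ for some $j$ with $\zeta^{a^{s-1}_j+1}=i_s$. Write $W_s=W_{a^s}$ for these points, and set
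\[B_\bi=S^{W_{a^0}\cap W_1}\otimes_{S^{W_1}}S^{W_1\cap W_2}\otimes_{S^{W_2}}\cdots\otimes_{S^{W_{k-1}}}S^{W_{k-1}\cap W_k}.\]
This is a singular Soergel bimodule in the sense of \cite{Wi}.

Complete $\V$ on the left at the point $a^{s-1}$, and take the $i_s$-eigenspace of $X$. Evaluating equivariant functions at the direction $j$ identifies this eigenspace with $\hat S^{W_{a^{s-1}}\cap W_{a^s}}$. An element $F\in Z$ acts on it by $F_{a^{s-1}}$ on the left and by $F_{a^s}$ on the right. Thus $e(\bi)\hat\V^k$ is the completion of $B_\bi$.

Put $b=a^k$. A path with eigenvalue sequence $\bi$ and endpoint $\mu$ leads from $a$ to a point $c=a+2\mu=wb$ with $w\in W'$. By \eqref{eq:chart}, it contributes rank one along the graph of the coset $wW_b$. Distinct cosets have distinct graphs, since $W'$ acts faithfully. So the endpoint-preserving maps between $B_\bi$ and $B_{\bi'}$ are exactly the $(S^{W_a},S^{W_b})$-bimodule maps if both words end at $b$. They are zero if the words end at different points of $\overline{\mathsf A}$. This proves the first assertion.

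Consequently the simple $\cA$-modules correspond to the indecomposable summands $B$ of the $B_\bi$, up to shift. On the simple module attached to $B$, the rank of $e(\bi)$ is the multiplicity of $B$ in $B_\bi$.

Put $\tilde B=S\otimes_{S^{W_a}}B\otimes_{S^{W_b}}S$. Each $S^{W_{s-1}\cap W_s}$ is a direct summand of $S$. So $\tilde B$ is a summand of the tensor product of the bimodules $S\otimes_{S^{W_{a^s}}}S$ for $0\le s\le k$, and is a Soergel bimodule. Endomorphisms commute with this finite free base change, so $\End\tilde B$ is graded local and $\tilde B$ is indecomposable. The restriction of $\tilde B$ is a sum of shifts of $B$, so $\tilde B$ and $b$ determine $B$.

Up to shift, $\tilde B=B_w$ for some $w$. Its generic rank is constant on cosets $xW_b$, so $w$ is the longest element of $wW_b$. That is, $w=w_c$ with $c=wb$. By \eqref{eq:soe}, the generic ranks of $B$ at the various endpoints are the coefficients of $K_c$. The generic ranks of $B_\bi$ count paths, so they are the coefficients of $f_\bi\ket a$. Hence $B$ has multiplicity $m_{\bi,c}$ in $B_\bi$.
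\end{proof}

\subsection{Simple characters}

\begin{thm}\label{thm:char}
Let $M$ be large in terms of $n$. The simple integral $\KK(\omega)$-modules are the $D_c$ of Proposition~\ref{prop:soe}, and $\dim e(\bi)D_c=m_{\bi,c}$ for all $\bi$ of length at most $n$. The simple integral $\BB_n(\omega)$-modules are the nonzero components $D_c(n)$.
\end{thm}

\begin{proof}
Combine Corollary~\ref{cor:stable}(2) with Proposition~\ref{prop:soe}. The idempotent $e(\bi)\in\cA$ acts as the projection onto the generalized $\bi$-eigenspace, because $(X_s-i_s)e(\bi)$ has positive degree. The last assertion follows from Section~\ref{sec:cat}.
\end{proof}

\section{Cyclotomic BMW algebras}\label{sec:cyc}

In this section we pass to the cyclotomic quotients and prove Theorems B and C.

\subsection{Cell modules}
Let $\bu=(u_1,\dots,u_r)\in I^r$, and let $\BB_n^\bu$ be the quotient of $\BB_n(\omega)$ by the relation $\prod_j(X_1-u_j)=0$. We assume that the parameters are $\bu$-admissible in the sense of \cite{RX}. Then $\cO(0)=\rho^{-1}$ and
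\[\cO(u)=\rho\,\frac{(u-\alpha)(u-\beta)}{u^2-1}\prod_j\frac{u-u_j^{-1}}{u-u_j}\]
for some $\alpha\in\{\zeta^{\pm1}\}$ and $\beta\in\{-\zeta^{\pm1}\}$. So (H1) holds. We keep the assumption (H2).

We recall the following from \cite{RX,WY}. The algebra $\BB^\bu_n$ is cellular. Its cell modules $S_n(\lambda)$ are indexed by the $r$-multipartitions with $n-|\lambda|\in2\ZZ_{\ge0}$, and they deform with the parameters. For generic $q,u_1,\dots,u_r$ they are simple, and have a seminormal basis indexed by the up-down tableaux of length $n$ from $\emptyset$ to $\lambda$.

The box in row $x$ and column $y$ of component $j$ has residue $u_jq^{2(y-x)}$. On a seminormal vector, $X_s$ acts by the residue of the box added at step $s$, or by the inverse of the residue of the box removed. The operator $E_s$ kills a seminormal vector unless the shapes at times $s-1$ and $s+1$ agree. It has rank one on the span of each maximal family of such tableaux that differ only at time $s$.

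Write $\langle\lambda|f_\bi\ket\emptyset$ for the coefficient of $\ket\lambda$ in $f_\bi\ket\emptyset$ in the Fock space. It counts the up-down tableaux ending at $\lambda$ whose eigenvalue sequence at $q=\zeta$ is $\bi$.

\begin{lem}\label{lem:cell}
There is an integral $\KK(\omega)$-module $S(\lambda)$ such that $\dim e(\bi)S(\lambda)=\langle\lambda|f_\bi\ket\emptyset$ for all $\bi$ of length at most $n$, and whose $n$-th component has the same composition factors as $S_n(\lambda)$.
\end{lem}

\begin{proof}
Deform the parameters admissibly over $\C[[t]]$, so that they become generic over $\C((t))$. There $\cap\cup\ne0$. So each object $k=n-2l$ is a retract of $n$, by an idempotent proportional to $E_{k+1}E_{k+3}\cdots E_{n-1}$. The generic cell module therefore extends to all objects $k\le n$, with zero components in the other parity. By the seminormal form, its $k$-th component has an eigenbasis indexed by the up-down tableaux of length $k$ ending at $\lambda$.

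All eigenvalues are units of $\C[[t]]$. By \eqref{eq:span}, the category over $\C[[t]]$ acts through a finitely generated $\C[[t]]$-module, so it preserves a lattice. Let $S(\lambda)$ be the reduction of such a lattice at $t=0$. The composition factors of a reduction do not depend on the lattice.
\end{proof}

\subsection{Decomposition numbers}

\begin{thm}\label{thm:dec}
Let $M$ be large in terms of $n$, and let $D_c(n)\ne0$. There is an expression $G_c=\sum_\bi g_\bi f_\bi$, with $g_\bi\in\mathbb Q$ and words of length at most $n$, such that $G_c\ket a=K_c$. For any such expression,
\[[S_n(\lambda):D_c(n)]=\langle\lambda|G_c\ket\emptyset .\]
In particular, $D_c(n)$ is a $\BB_n^\bu$-module if and only if $\langle\lambda|G_c\ket\emptyset\ne0$ for some cell module $S_n(\lambda)$.
\end{thm}

\begin{proof}
For a simple integral $\KK(\omega)$-module $D$, let $k$ be least with $D(k)\ne0$. The $E_s$ act as zero on $D(k)$. So $D(k)$ is a simple module over the affine Hecke algebra of $GL_k$, and it determines $D$. The formal characters of the simple modules of that algebra are linearly independent \cite{Ar}. Looking at the least $k$ involved in a linear relation, we conclude that the formal characters of the $D_c$ are linearly independent.

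By Theorem~\ref{thm:char}, the matrix $(m_{\bi,c})$ thus has linearly independent columns. Hence $G_c$ exists. The equation $G_c\ket a=K_c$ says that $\sum_\bi g_\bi m_{\bi,c'}=\delta_{c,c'}$ for all $c'$. Therefore
\[[L:D_c]=\sum_\bi g_\bi\dim e(\bi)L\]
for every integral module $L$. Apply this to the module $S(\lambda)$ of Lemma~\ref{lem:cell}, and pass to the $n$-th component. The last assertion holds because every simple module of a cellular algebra occurs in a cell module.
\end{proof}

\subsection{The grading}

\begin{thm}\label{thm:graded}
For large $M$, the algebra $\BB^\bu_n$ is the quotient of $\cA(n,n)$ by a homogeneous ideal. In particular, $\BB^\bu_n$ has a $\ZZ$-grading in which $e(\bi)$ has degree $0$ and $e(\bi)\log(X_s/i_s)$ has degree $1$.
\end{thm}

\begin{proof}
All eigenvalues of the $X_s$ on $\BB_n^\bu$ lie in $I$, since this is true on the cell modules. So Corollary~\ref{cor:stable}(1) gives a surjection $\Psi:\cA(n,n)\to\BB_n^\bu$ that kills $\cA(n,n)_{\ge d}$, for some $d\le M-C$.

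Let $\mathcal J$ be the ideal generated by $\cA(n,n)_{\ge d}$, by $\fm$, and by the elements $\xi_1^{r(i_1)}e(\bi)$, where $r(i)$ is the multiplicity of $i$ in $\bu$. This ideal is homogeneous. Modulo $\fm$, the elements $\xi_1^{r(i_1)}e(\bi)$ generate the same ideal as $\prod_j(X_1-u_j)$. Hence $\Psi$ kills $\mathcal J$.

By Proposition~\ref{prop:stable}(1), $\Phi$ induces a surjection $\BB_n^\bu\to\cA(n,n)/\mathcal J$. Its composite with $\Psi$ is the identity, so it is an isomorphism.
\end{proof}

\end{document}
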